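\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{mproposition}{Proposition}
\renewcommand{\themproposition}{\Alph{mproposition}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{mainprecise}{Main Theorem (precise form)}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\D{{\mathbb D}}
\def\eps{\varepsilon}
\def\O{{\rm O}}
\def\id{{\rm id}}
\def\g{{\mathfrak g}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\End}{End}
\newcommand{\sep}{\medskip\begin{center}$\diamond$\end{center}\medskip}

\title[Robust wandering Fatou components]{An open set of holomorphic endomorphisms with a wandering Fatou component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for large $k$ and $d$, the space of holomorphic endomorphisms of degree $d$ of $\P^k(\C)$ contains a non-empty open set in which every map has a wandering Fatou component and infinitely many attracting cycles. So in high dimension, the finiteness theorems of Sullivan and Fatou fail even for generic maps. The proof produces a renormalization operator with no unstable direction. It is based on self-simulation, in the spirit of G\'acs' work on cellular automata.
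\end{abstract}

\maketitle

\section*{Introduction}

Let $\End_d(\P^k)$ be the space of holomorphic endomorphisms of degree $d\geq 2$ of $\P^k=\P^k(\C)$, with its Euclidean topology. The \emph{Fatou set} of such a map is the largest open set on which its iterates form a normal family. A component of this set is \emph{wandering} if it is not eventually periodic.

For $k=1$, the Fatou set is governed by two finiteness theorems. By Fatou's, there are finitely many attracting cycles. By Sullivan's \cite{sul}, which was recently given a new proof by Ye \cite{ye1}, there is no wandering component.

Both fail for $k=2$. Maps with infinitely many attracting cycles were found by Gavosto \cite{gav} and Buzzard \cite{buz}, following Newhouse \cite{new}. The first wandering components were constructed by Astorg, Buff, Dujardin, Peters and Raissy \cite{abdpr}, from an idea of Lyubich; see \cite{abp,hp} for further examples of this kind. Berger and Biebler \cite{bb}, building on \cite{cv,ks}, then showed that wandering components occur for a locally dense set of real H\'enon maps of degree $6$. In the other direction, Sullivan's theorem has been extended to several classes of skew-products \cite{js,ye2}. We refer to \cite{duj} for a survey.

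All these wandering domains rest on exact coincidences: either a parabolic point, or an infinite sequence of adjustments of the parameters. It was therefore natural to expect that Sullivan's theorem would survive for generic maps, or for almost every map. The situation for attracting cycles is similar. Infinitely many of them coexist on residual subsets of open sets, and for all parameters in locally generic families of finite smoothness \cite{ber}, but Palis conjectured for smooth systems that those with finitely many attractors are dense \cite{pal}. We prove that for endomorphisms of $\P^k$, neither expectation is correct.

\begin{maintheorem}
There is an integer $k_0$ such that for every $k\geq k_0$ and every large enough $d$, the space $\End_d(\P^k)$ contains a non-empty open set, all of whose elements have a wandering Fatou component and infinitely many attracting cycles.
\end{maintheorem}

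The phenomenon takes place in a bounded part of $\C^k$, and the same polydisk wanders for all the maps.

\begin{mainprecise}
For $k\geq k_0$ there exist a polynomial map $f_0:\C^k\to\C^k$, a compact set $\mathcal X\subset\C^k$, a polydisk $B$ and $\eta>0$ with the following property. If $f$ is a holomorphic endomorphism of $\P^k$ and $|f-f_0|<\eta$ on $\mathcal X$, then the orbit of $B$ stays in $\mathcal X$, the Fatou component containing $B$ is wandering, and $f$ has attracting cycles of arbitrarily large period.
\end{mainprecise}

The first statement follows: for $d>\max(1,\deg f_0)$ and small $c\neq0$, the map $f_0+c\,(x_1^d,\dots,x_k^d)$ extends to an element of $\End_d(\P^k)$ satisfying the assumption, and the assumption is open.

The dimension $k_0$ given by the proof is large, and we have not tried to compute it. We do not know what happens for $k=2$, and we make no claim about real or smooth dynamics.

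\sep

The usual renormalization operators have unstable directions, so that infinitely renormalizable maps are exceptional. We construct one that has none.

It is convenient to work with piecewise defined maps. A \emph{system} $F$ is given by a finite directed graph. Each vertex, or \emph{state}, carries a copy of $\C^k$. Each edge $e:s\to s'$ carries a polydisk $D_e\subset\D^k$ in the copy $s$ and a holomorphic map $F_e$ from $D_e$ to the copy $s'$. Edges with the same origin have polydisks with disjoint closures. For a path $w$, we write $F_w$ for the composition along $w$, where it is defined. A nearby system has the same graph, the same polydisks, and uniformly close maps.

\begin{mproposition}\label{key}
For $k\geq k_0$ there is a system $M$, whose maps are holomorphic near the $\overline{D_e}$, with the following additional structure. There is a state $o$, a substitution $\sigma$ taking each edge to a path of length at least $2$ from $o$ to $o$, and for each state $s$ an injective affine contraction $\iota_s$ from the copy $s$ to the copy $o$, such that:
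\begin{enumerate}
\item If $F^0$ is close enough to $M$, there are systems $F^1,F^2,\dots$ and univalent maps $\iota^m_s$, as close as we wish to $M$ and $\iota_s$ uniformly in $m$, with
\[F^m_{\sigma(e)}\circ\iota^m_s=\iota^m_{s'}\circ F^{m+1}_e\quad\text{on }D_e,\text{ for every edge }e:s\to s'.\]
The $\iota_s^m$ are defined on a fixed polydisk containing the closures of all the $D_e$ and $M_e(D_e)$.
\item There is a closed polydisk $B$ in the copy of some state $s_0$, and a path along which $M$ maps $B$ into the interior of $\iota_{s_0}(B)$.
\item There is a closed path along which $M$ is the map $x\mapsto x/2$ on $\D^k$.
\item If $\xi$ is an infinite path and $\sigma(\xi)$ has period $p$, then $\xi$ has a period at most $p/2$.
\end{enumerate}
\end{mproposition}

The system $M$ is a computer. It stores information in the digits of its coordinates, as in Moore's work \cite{moo}, and runs a program that simulates $M$ itself at a smaller scale. The program is written so that any perturbation cancels to first order. This is done in three stages.
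\begin{itemize}
\item[-] If an operation makes the same error each time it is used, we repeat it in several coordinate frames, chosen so that the errors add up to almost nothing.
\item[-] In reality the error also depends on the state of the program. We remove this dependence by hiding that state in remote digits, and by cancelling in the same way the errors made while consulting it.
\item[-] The coordinates which hold the program cannot be protected, and their errors grow. But there is a bounded number of them, the growth has an exponent independent of $k$, and the next level uses other coordinates. If $k$ is large, each coordinate gains more while it waits than it loses while it serves.
\end{itemize}

Several ideas are borrowed from other subjects. Resisting noise by self-simulation is G\'acs' method for cellular automata \cite{gac}, adapted to tilings in \cite{drs}. Cancelling an unknown systematic error by averaging over a group of frames is known in quantum control as dynamical decoupling \cite{vkl,kv}; see also \cite{bg}. Lemma~\ref{lem:one} contains a rigidity computation in the style of Weil \cite{wei}. No result from these papers is needed.

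\sep

Section~\ref{sec:thm} derives the Main Theorem from Proposition~\ref{key}. Section~\ref{sec:words} carries out the first stage above. The system $M$ is built in Section~\ref{sec:machine}, which contains the second stage. The proof of Proposition~\ref{key} is completed in Section~\ref{sec:attr}.

\section{Existence of wandering domains}\label{sec:thm}

We assume Proposition~\ref{key} and prove the precise form of the Main Theorem.

Number the states, and identify the copy $s$ with $\C^k$ by the translation of vector $(3s,0,\dots,0)$. Then $M$ becomes a map on a disjoint union $\mathcal X$ of closed polydisks. It is a uniform limit of polynomial maps. Indeed, each state has one or two polydisks, and two disjoint polydisks have disjoint projections to some coordinate axis. So it suffices to multiply Taylor polynomials by one-variable polynomials approximating locally constant functions on disjoint disks, which exist by Runge's theorem.

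Let $f_0$ be such an approximation. Any $f$ close to $f_0$ on $\mathcal X$ defines a system $F^0$ close to $M$. Let $F^m$ and $\iota^m_s$ be as in Proposition~\ref{key}(1), and put
\[I^m_s:=\iota^0_o\circ\cdots\circ\iota_o^{m-2}\circ\iota^{m-1}_s.\]
These maps send an orbit of $F^m$ with itinerary $\xi$ into an orbit of $f$ with itinerary $\sigma^m(\xi)$.

By (3), each $F^m$ has an attracting cycle. It gives an attracting cycle of $f$, whose period is at least $2^m$ by (4).

Property (2) is open, so for every $m$ some iterate of $F^m$ maps $B$ into $\iota^m_{s_0}(B)$. By induction, there are times $t_m\to\infty$ such that the orbit of $B$ stays in $\mathcal X$ up to time $t_m$ and
\[f^{\circ t_m}(B)\subset I^m_{s_0}(B).\]
Hence the interior of $B$ lies in the Fatou set. Moreover, the diameter of $f^{\circ t_m}(B)$ tends to $0$, and for $x\in B$ the itinerary of $f^{\circ t_m}(x)$ is in the image of $\sigma^m$.

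Fix $x$ in the interior of $B$, and suppose that $f^{\circ a}(x)$ and $f^{\circ(a+p)}(x)$ lie in the same Fatou component $\Omega$, with $p\geq1$. Along a subsequence, $f^{\circ(t_m-a)}$ tends to a constant near $f^{\circ a}(x)$, hence on $\Omega$. So for each $i\geq 0$, the points $f^{\circ(t_m+i)}(x)$ and $f^{\circ(t_m+p+i)}(x)$ have the same limit, and lie in the same polydisk for large $m$. Thus the itineraries of the points $f^{\circ t_m}(x)$ accumulate on a sequence of period $p$. By compactness, this sequence is in the image of every $\sigma^m$. This contradicts (4), so the Fatou component of $x$ is wandering.\qed

\section{Self-correcting words}\label{sec:words}

\subsection{Notation}

The coordinates of $\C^k$ are called \emph{registers}. Put $q:=600$ and $Q:=2^q$. Let $\Lambda$ consist of the integers $1,\dots,Q$, their inverses, and the roots of unity of order at most $Q$. Set
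\[m_\lambda(x):=\lambda x,\quad \tau_c(x):=x+c,\quad \pi_c(x):=\frac{x}{1+cx},\quad h_c(x):=\frac{x}{\sqrt{1+cx^2}}.\]
Each of the last three families is a one-parameter group.

Let $z\in\C^k$ be close to $z^0:=(\frac14,\dots,\frac14)$. The \emph{letters} of the register $a$ are:
\begin{itemize}
\item the maps with domain $\D^k$ which act on $x_a$ by $m_\lambda$ ($\lambda\in\Lambda$), $\tau_{\pm1/4}$, $\pi_{\pm1/4}$ or $h_{\pm z_a}$, and fix the other coordinates;
\item two \emph{reading letters} $r_\pm$, equal to the identity on $\{x\in\D^k~;~x_a\in\Delta_\pm\}$, where $\Delta_\pm:=D(\pm\frac12,\frac14)$.
\end{itemize}
The domain of a letter $t$ is denoted by $D_t$. A word $w=t_r\cdots t_1$ is applied from right to left, and the words $t_i\cdots t_1$ are its \emph{prefixes}. It is \emph{admissible} on a set if each successive image lies in the domain of the next letter. We then say that it \emph{realizes} the composed map. We write $w^{-1}$ for the word of inverse letters in reverse order, and $w^\varphi:=\varphi^{-1}w\varphi$.

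Suppose that each $t_i$ is replaced by $t_i+Dt_i\cdot v_i$, where $v_i$ is a holomorphic vector field. To first order, $w$ becomes $w+Dw\cdot\err(w)$, where the \emph{error} of $w$ is
\[\err(w):=\sum_i (t_{i-1}\cdots t_1)^*v_i .\]
It satisfies the chain rule $\err(w'w)=\err(w)+w^*\err(w')$. All letters have diagonal differentials, so \emph{the $b$-th component of $\err(w)$ involves only the $b$-th components of the $v_i$}. These components may of course depend on all the variables. We denote by $\|v\|_b$ the supremum of the moduli of the $b$-th components of a family $v$.

If $X$ is a vector field, $dX(w):=w^*X-X$ also satisfies the chain rule. An error of this form disappears after conjugating by $\id+X$. For $\kappa\in\C^k$, let $\dot\kappa(t)$ be the error caused by moving $z$ in the direction $\kappa$. It is $\mp\frac12\kappa_ax_a^3\partial_a$ if $t=h_{\pm z_a}$ acts on the register $a$, and $0$ for other letters.

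Finally, $n$ is a large integer and
\[\eps:=8^{-n},\qquad \delta:=\eps^{100},\qquad y:=x/\delta,\qquad\rho:=4Q .\]
Constants in $\O(\cdot)$ may depend on $k$ but not on $n$. An \emph{absolute} constant depends on neither. Errors are always computed at $z=z^0$.

\begin{mproposition}\label{words}
For large $n$, there is a word $W_t$ for each letter $t$ with the following properties.
\begin{enumerate}
\item For $z$ close to $z^0$, in the coordinate $y$, the word $W_t$ is admissible on $\overline{D_t}$ and realizes $t$. The words $W_{r_\pm}$ of a register coincide up to their first reading letter, which is $r_\pm$. The other words contain no reading letter, and no word ends with one.
\item Suppose that all occurrences of a letter $t$ are perturbed by the same bounded vector field $v_t$ on $D_t$. Then there are a vector field $X$ on $D(0,\rho)^k$ and $\kappa\in\C^k$, depending linearly and continuously on $v$, such that in the coordinate $y$,
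\[\big\|\err(W_t)-dX(t)-\dot\kappa(t)\big\|_b=\O\big(\delta^{1/2}\|v\|_b\big)\quad\text{on }D_t\text{, for all }b.\]
\item The length of $W_t$ is at most $\delta^{-2}$. Each prefix, viewed as a map $y\mapsto x$, has derivative of modulus at least $\delta^2$ in each register.
\item A position in $W_t$ can be recorded by a \emph{bookmark} of at most $C_0n+\O(1)$ bits, with $C_0$ absolute. A Turing machine independent of $k$ and $n$, given $n$ in unary and a table depending only on $k$, computes from a bookmark the next letter and the next bookmark, in linear space and polynomial time.
\end{enumerate}
\end{mproposition}

\begin{proof}[Outline of the proof]
In Step 1, we realize M\"obius maps at scale $\delta$, with errors that are large but essentially infinitesimal M\"obius maps. In Step 2, we cancel these errors exactly, using relations in the M\"obius group. The resulting maps are then used to correct $h$ in Step 3, and the reading letters in Step 4. The only purpose of $h$ is to send the disks $\Delta_\pm$ deep inside themselves by a single word, which no M\"obius map can do.
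\end{proof}

Since components do not mix, we may assume that $\|v\|_b\leq1$ for all $b$.

\subsection{Balanced lists}

Let
\[j:=\tau_{1/4}\,m_{-1/8}\,\pi_{1/4}\,m_{1/2},\qquad\text{that is,}\qquad j(y)=\frac{8-y}{4(8+y)} .\]
For $\nu\in\{q,q+1\}$ and $\zeta=e^{2\pi i/\nu}$, consider the $\nu^2$ maps $\psi(y)=\zeta^\alpha j(\zeta^\beta y)$, with $\alpha,\beta\in\mathbb Z/\nu$.

\begin{lemma}\label{lem:null}
If $u$ is a holomorphic vector field on $D(0,r)$ with $r\geq1$, then
\[\sum_\psi\psi^*u=\O\big(r^{-q-1}\sup|u|\big)\quad\text{on }\overline D(0,2).\]
The sum vanishes if $u$ is a polynomial of degree at most $2$.
\end{lemma}

\begin{proof}
Summing over $\alpha$ keeps only the terms of $u$ whose degree is $1$ modulo $\nu$. Those of degree greater than $1$ obey the estimate, since $|j|<1/2$ on $\overline D(0,2)$. For the linear term, $j^*(y\partial)=\frac1{16}(y^2-64)\partial$, and this is killed by summing over $\beta$.
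\end{proof}

Given a set $A$ of registers, let an independent $\psi$ act on each of them. This gives two families of maps, of coprime cardinalities $q^{2|A|}$ and $(q+1)^{2|A|}$. By repeating each family a suitable number of times, we get two \emph{balanced lists} $(\varphi_0,\dots,\varphi_J)$ and $(\psi_1,\dots,\psi_J)$, whose lengths differ by one.

Write $\eps\psi$ for $\psi$ followed by $m_{1/8}^n$ in each register of $A$. Let $u$ be a vector field bounded by $1$ when the coordinates in $A$ range over $\D$. Then
\begin{equation}\label{eq:bal}
\Big(\sum_i(\eps\psi_i)^*u\Big)_b=\begin{cases}\O(\eps^q)&\text{if }b\in A,\\ J\,u_b|_{x_A=0}+\O(\eps^q)&\text{if }b\notin A,\end{cases}
\end{equation}
and likewise for the other list, with $J+1$ in place of $J$. The first line is Lemma~\ref{lem:null}. The second is the averaging of a Taylor series over roots of unity.

If $g$ and $g'$ realize inverse maps which do not move the registers in $A$, the \emph{rehearsal} of $g$ is the word
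\[g^{\varphi_J}\,g'^{\,\psi_J}\,g^{\varphi_{J-1}}\cdots g'^{\,\psi_1}\,g^{\varphi_0}.\]
It realizes the same map as $g$. Apart from the errors of the conjugating words, its error is $\sum\varphi_i^*\err(g)+g^*\sum\psi_i^*\err(g')$. We will use it with the lists rescaled on the left or on the right.

\subsection{Step 1: M\"obius maps at scale $\delta$}

From now on, maps and errors are read in the coordinate $y$. The \emph{generators} of a register are the maps $m_\lambda$ ($\lambda\in\Lambda$), $\tau_{\pm1}$ and $\pi_{\pm1}$. The domain of $\pi_{\pm1}$ is the half-plane $\Re(\pm y)>-1$, and the others are defined on $\C$. Thus the image of each generator is the domain of its inverse. If $c$ is a product of elements of $\Lambda$, then $\tau_c=m_c\tau_1m_c^{-1}$ and $\pi_c=m_c^{-1}\pi_1m_c$ are words in the generators.

Call a vector field \emph{quadratic} if, for each $b$, its $b$-th component is a polynomial of degree at most $2$ in $y_b$, with coefficients holomorphic in the other variables. This class is stable under pull-back by generators.

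\begin{lemma}\label{lem:macro}
Each generator is realized by a word of length $\O(\delta^{-1})$. On any given compact subset of its domain, this word is admissible for large $n$, and its error is the sum of a quadratic field of size $\O(\delta^{-2})$ and a remainder $\O(\delta)$.
\end{lemma}

\begin{proof}
Suppose that a letter is applied at the point with coordinates $x_b=x_b^0+\delta_by_b$, where $|x^0_b|\leq3/4$ and $|\delta_b|\leq\delta$. By Taylor's formula in $x_b$, the $b$-th component of its error is a quadratic term of size $\O(1/|\delta_b|)$, plus $\O(\delta^2)$.

This settles the case of $m_\lambda$, for which we use the letter itself. For $\pi_{\pm1}$, we repeat the letter $\pi_{\pm1/4}$ exactly $4/\delta$ times. The prefixes are M\"obius maps, uniformly bounded on compact subsets of the half-plane, and the claim follows.

For $\tau_{\pm1}$, define words in the original coordinate $x$ by
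\[T_0:=\tau_{1/4},\qquad T_{i+1}:=(m_9m_{1/8})\,T_i\,(m_8m_{1/9})\,T_i^{-1}.\]
Then $T_i$ realizes the translation by $c_i:=8^{-i}/4$ and has length $\O(2^i)$. Its prefixes are affine, with derivative between $\frac19(\frac89)^i$ and $1$. By induction, along $T_i^{\pm1}$ the modulus of a point increases by at most $c_0+\frac98\sum_l c_l=\frac47$. We use $T_{100n}^{\pm4}$. It has $\O(\delta^{-1/3})$ letters, each applied as above with $|\delta_b|\geq\delta^{1.1}/9$.
\end{proof}

\subsection{Step 2: exact cancellation}

We first consider one variable. Let $\g$ be the space of polynomial vector fields of degree at most $2$, with basis $(\partial,y\partial,y^2\partial)$. Give each generator $t$ an error $e_t\in\g$. A \emph{loop} is a word in the generators which is admissible on $\overline D(0,\rho)$ and realizes the identity.

\begin{lemma}\label{lem:one}
There are loops $\ell_t$, independent of the errors, and $X\in\g$ depending linearly on the errors, such that $\err(t\,\ell_t)=dX(t)$ for every generator $t$.
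\end{lemma}

\begin{proof}
The error of a loop is a linear function of $(e_t)$ with values in $\g$. Let $\mathcal K$ be the additive semigroup of these functions. Call \emph{frame} a word which is admissible on $\overline D(0,\rho)$ and maps this disk into itself. Let $R$ be the ring generated by $\Lambda$, and $\omega:=m_{-1}$.

\medskip\noindent{\bf Claim 1:} $\mathcal K$ is a group.

If a word $U$ realizes $\omega$ and the coefficient of $y\partial$ in $\err(U)$ is $c$, then $\err(U^2)=2c\,y\partial$. For $\beta$ a small power of $1/2$, the word $\varphi:=\tau_1m_{-4\beta/3}\pi_\beta$ is a frame, and
\[\varphi^*(y\partial)=\Big(y(1+\beta y)-\frac3{4\beta}(1+\beta y)^2\Big)\partial .\]
The coefficient of $y\partial$ in this field is $-1/2$. Given a loop $w$, put
\[U:=\omega\,\varphi^{-1}\varphi\,w,\qquad V:=\omega\,\varphi^{-1}U^2\varphi\,w .\]
Then $\err(V)=\err(U)+\varphi^*\err(U^2)$ has no term in $y\partial$, so $\err(V^2)=0$. Deleting the prefix $w$ from $V^2$ leaves a loop with error $-\err(w)$.

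\medskip\noindent{\bf Claim 2:} $\mathcal K$ is stable under all $3\times3$ matrices with entries in $R$.

For a frame $\varphi$ and a loop $w$, we have $\varphi^*\err(w)=\err(w^\varphi)-\err(\varphi^{-1}\varphi)$. So $\mathcal K$ is a module over the ring $\mathcal A$ generated by the operators $\varphi^*$. Let $E$ be the projection onto $y^2\partial$. Since $m_{1/2}^*={\rm diag}(2,1,\frac12)$, the ring $\mathcal A$ contains $(m_{1/2}^*-2)(m_{1/2}^*-1)=\frac34E$. Multiplying by $m_\lambda^*$ with $|\lambda|\leq1$, we get $RE\subset\mathcal A$.

The frames $y\mapsto(y+c)/2$, for $c=0,\pm1$, pull $y^2\partial$ back to $\frac12(y+c)^2\partial$. These three fields span $R^3$. The frames $\varphi=\frac12\pi_{c\beta}$, for $c=0,\pm1$, give operators $E\varphi^*$ whose last rows are $(2c^2\beta^2,c\beta,\frac12)$. These span the dual of $R^3$. The claim follows.

\medskip
Let $\mathcal L$ be the $R$-module spanned by the coefficients of elements of $\mathcal K$. It consists of linear forms in $(e_t)$. By Claim 2, every function whose three coefficients lie in $\mathcal L$ belongs to $\mathcal K$. So the lemma follows from the next claim.

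\medskip\noindent{\bf Claim 3:} for some $X$, all coefficients of $e_t-dX(t)$ lie in $\mathcal L$.

Let $\mathcal N$ be the quotient of the space of linear forms by $\mathcal L$. View the perturbed generators as M\"obius maps over the ring $R\oplus\mathcal N$, where $\mathcal N^2=0$. Every relation between generators which is admissible near $y=0$ holds exactly over this ring, because conjugating by a power of $m_{1/2}$ turns it into a loop. We must show that the perturbed generators are simultaneously conjugate to the original ones.

From $\omega^2=\id$ we get $e_\omega=dX(\omega)$ with $X=-e_\omega/2$, so we may assume that $\omega(y)=-y$ exactly. Each perturbed $m_\lambda$ commutes with $\omega$, hence is linear. If $\lambda$ is a root of unity then $m_\lambda$ is exact, because its order is invertible in $R$.

The relation $\omega\tau_1\omega=\tau_1^{-1}$ gives $\tau_1(y)=(y+u)/(sy+1)$ with $u-1$ and $s$ in $\mathcal N$. Comparing lower left entries in $m_2\tau_1m_2^{-1}=\tau_1^2$ gives $s/2=2s$, so $s=0$. Conjugating by a linear map, we arrange that $u=1$. The relations $m_p\tau_1m_p^{-1}=\tau_1^p$ now show that every $m_p$ is exact.

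In the same way, $\omega\pi_1\omega=\pi_1^{-1}$ and $m_2^{-1}\pi_1m_2=\pi_1^2$ give $\pi_1(y)=y/(1+u'y)$. Evaluating the relation
\[\pi_1\tau_{1/2}=\tau_{1/3}\,m_{4/9}\,\pi_{2/3}\]
at $y=0$ gives $u'=1$. The remaining generators are inverses of those already treated.
\end{proof}

We return to $k$ variables.

\begin{lemma}\label{lem:clean}
There is a vector field $X=\O(\delta^{-2})$ on $\overline D(0,\rho)^k$, linear in $v$, such that each generator $t$ of each register is realized by a word of length $\O(\delta^{-1})$ with error $dX(t)+\O(\delta)$. This holds on compact subsets of the domain of $t$ which lie in $\overline D(0,\rho)^k$ together with their image.
\end{lemma}

\begin{proof}
Start with the words of Lemma~\ref{lem:macro}. For $b=1,\dots,k$ in turn, we replace every generator by a word in the current generators, independent of $n$. The remainders $\O(\delta)$ are only multiplied by constants, so we ignore them. The errors then stay quadratic.

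At stage $b$, apply Lemma~\ref{lem:one} to the $b$-th components of the errors of the generators of the register $b$, the other coordinates being parameters. This gives a field $X_b\partial_b$, and we replace each such generator $t$ by $t\,\ell_t$. After subtracting $d(X_b\partial_b)$ from all errors, these new generators have no error in the component $b$.

Next, replace each generator of another register by its rehearsal, with $A=\{b\}$. Here the balanced lists are precomposed with $m_{1/\rho}$ and written in the new generators. By the last assertion of Lemma~\ref{lem:null}, the $b$-th component of the error of the rehearsal vanishes.

The components treated at earlier stages remain zero, since components do not mix. Stage $b$ restricts only the range of $y_b$, to $\overline D(0,\rho)$. We take $X=\sum X_b\partial_b$.
\end{proof}

In the rest of this section, ``error'' means $\err(w)-dX(w)$. All M\"obius maps are written with the words of Lemma~\ref{lem:clean}, each of which has error $\O(\delta)$. In particular, this defines $W_t$ when $t$ is $m_\lambda$, $\tau_{\pm1/4}$ or $\pi_{\pm1/4}$.

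\begin{lemma}\label{lem:local}
Let $A$ be a set of registers, and let $y_b^0\in\{0,\pm\frac12\}$ for $b\in A$. Let $w$ realize the identity when the $y_b$, $b\in A$, lie in fixed neighborhoods of the $y_b^0$. Suppose that its error is $\O(\delta^{-2})$ in the components in $A$, and $\O(\delta/\eps)$ in the others. Then there is a word $w^\sharp$ with prefix $w$ which realizes the identity with error $\O(\delta/\eps)$ when $|y_b-y_b^0|\leq\eps/20$ for $b\in A$.
\end{lemma}

\begin{proof}
In the coordinate $(y_b-y_b^0)/\eps$, let the maps $\tau_{-1/4}\,\psi\,j^{-1}\tau_{1/4}$ act independently on each register $b\in A$, with $\nu=q$. They are defined on $\overline D(0,1/20)$, and one of the resulting maps $\chi$ is the identity. Let $w^\sharp$ be the product of the $w^\chi$, starting with $w$. By Lemma~\ref{lem:null}, the copies of $w$ contribute $\O(\eps^q\delta^{-2})$ to the components in $A$. Each $\chi$ consists of $\O(n)$ generators, and its prefixes have derivatives bounded below, so the words $\chi^{\pm1}$ contribute $\O(n\delta)$.
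\end{proof}

\subsection{Step 3: the letter $h$}

Fix a register $a$ and write $z=z_a$. The words $m_{1/8}^{100n}\,h_{\pm z}\,m_8^{100n}$, in the original letters, realize $h_{\pm z}$ in the coordinate $y$. Their errors are $\O(\delta^{-2})$ for $|y_a|\leq3/4$. Rehearse each of them, with $A$ the set of all other registers and with the lists $\eps\varphi_i$ and $\eps\psi_i$. By \eqref{eq:bal}, we obtain words $g$ and $g'$ realizing $h_z$ and $h_{-z}$. For $|y_a|\leq1/2$, each has an error of the form
\[u(y_a)\partial_a+\O(\delta/\eps),\quad\text{with }u=\O(\delta^{-2})\text{ holomorphic in }y_a\text{ alone}.\]
Apply Lemma~\ref{lem:local} to $g'g$, with $A=\{a\}$ and $y_a^0=0$, and write $(g'g)^\sharp=\bar g\,g$.

Say that a pair $(g,\bar g)$ has \emph{type} $(\alpha,u)$ if:
\begin{itemize}
\item $g$ and $\bar g$ realize $h_{\alpha z}$ and $h_{-\alpha z}$;
\item $u$ is holomorphic and $\O(\delta^{-2})$ on a disk about $0$ independent of $n$;
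\item for $|y_a|\leq c\,\eps$, with $c>0$ independent of $n$, the errors of $g$ and $\bar gg$ are $u(y_a)\partial_a+\O(\delta/\eps)$ and $\O(\delta/\eps)$.
\end{itemize}
We have just built a pair of type $(1,u)$.

Suppose that $u$ vanishes at $0$ to order at least $l\geq 0$, with $l\neq3$. Conjugation by $m_{1/2}$ divides $\alpha$ by $4$, and multiplies the coefficient of $y^l$ in $u$ by $2^{1-l}$. Pull-back by a map $h_c$ does not change this coefficient. So the word
\[g^2\,\big(m_2\,\bar g\,m_{1/2}\big)^{2^l},\]
together with the reversed word in which $g$ and $\bar g$ are exchanged, has a type $(\alpha',u')$ in which $u'$ vanishes to order at least $l+1$, and
\[\alpha'=(2-2^{l-2})\,\alpha\neq0 .\]

Do this for $l=0,1,2$. Then set aside the cubic term of $u$, which stays cubic under these operations because $y^3\partial$ generates the group $(h_c)$. Continue with $l=4,\dots,q$. We reach a pair of type $(\alpha,u)$ with
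\[u(y)=c_3\,y^3+\O(\delta^{-2}|y|^{q+1}).\]
The rational number $\alpha$ is independent of $n$ and has no prime factor larger than $Q$. Exchanging $g$ and $\bar g$ if necessary, we have $\alpha>0$.

Let $\gamma$ be $\eps$ divided by the numerator of $\alpha$ and by a large fixed power of $2$. Then $N:=1/(\alpha\gamma^2)$ is an integer. Put
\[W_{h_z}:=m_\gamma^{-1}g^Nm_\gamma,\qquad W_{h_{-z}}:=m_\gamma^{-1}\bar g^Nm_\gamma .\]
These words realize $h_{\pm z}$ on the closed unit polydisk. They contain $\O(\eps^{-2})$ copies of $g$ or $\bar g$, applied at scale comparable to $\eps$. So their errors are $\mp\frac12\kappa_ay_a^3\partial_a+\O(\delta\eps^{-4})$, for some $\kappa_a\in\C$ linear in $v$.

\subsection{Step 4: the reading letters}

Let $\Psi$ be the word which applies $W_{h_z}$ to the register $a$ exactly $\eps^{-2}$ times, then multiplies this register by $1/(4\eps)$ and all the others by $\eps^2$. Each application of $h_{1/4}$ adds $1/4$ to $1/y_a^2$, and $\Re(1/y_a^2)>0$ on $\overline{\Delta_\pm}$. So the orbit of $\overline{\Delta_\pm}$ stays in $\D$, and for $z=1/4$,
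\[\Psi(y)_a=\pm\frac12\Big(1+\frac{4\eps^2}{y_a^2}\Big)^{-1/2}=\pm\frac12+\O(\eps^2)\quad\text{on }\overline{\Delta_\pm}.\]
The successive compositions have derivatives bounded below by a constant times $\eps^3$.

The word $w_\pm:=m_{1/8}^{100n}\,r_\pm\,m_8^{100n}$, in the original letters, realizes the identity near the point $y^0$ with $y^0_a=\pm\frac12$ and all other coordinates $0$. Its error is $\O(\delta^{-2})$. Apply Lemma~\ref{lem:local}, with $A$ the set of all registers, and put
\[W_{r_\pm}:=\Psi^{-1}\,w_\pm^\sharp\,\Psi ,\]
where $\Psi^{-1}$ is written with $W_{h_{-z}}$. The cubic terms in the errors of $\Psi$ and $\Psi^{-1}$ cancel each other. What remains is $\O(\eps^{-2}\cdot\eps^{-3}\cdot\delta\eps^{-4})=\O(\delta^{1/2})$.

\subsection{End of the proof of Proposition~\ref{words}}

We have proved (2). The identities between maps used above hold for all $z$, and admissibility on a compact set is an open condition. This gives (1).

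The words $W_{r_\pm}$ are the longest, with $\O(n\eps^{-4}\delta^{-1})$ letters. The derivatives of prefixes are bounded below by a constant times $\delta^{1.1}\eps^5$. This gives (3).

Every $W_t$ is obtained by substituting into one another words independent of $n$, which we list in the table, and two constructions that depend on $n$. These are the words $T_i$ with $i\leq100n$, and powers whose exponent is a constant times $8^i$ with $i\leq100n$. They are nested at most four deep. A position in $T_i$ is given by $i$ choices among boundedly many subwords, and a position in a power by a binary counter. So a bookmark consists of at most four such strings and of $\O(1)$ further bits. It is advanced by table look-ups and by incrementing these strings. This gives (4).\qed

\section{A machine which simulates itself}\label{sec:machine}

A \emph{machine} is a system in which each edge carries a letter. From each state there issues either one edge, carrying a non-reading letter, or two edges, carrying the letters $r_\pm$ of one register.

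Fix $K\geq2$ and $k\geq10K$. The first $10K$ registers are divided into blocks of ten, numbered from $0$ to $K-1$. The registers of block $0$ are the \emph{control} registers, and all others are \emph{passive}. We describe a machine $M$ which does not depend on $n$. Given the table of any machine as data, it simulates that machine using the words $W_t$. We will then give it the table of the machine $M'$, which is $M$ with block $i$ replaced by block $i+1$ modulo $K$.

\subsection{Stacks}

The words $p_\pm:=\tau_{\pm1/4}^2m_{1/8}$ realize $x\mapsto\pm\frac12+\frac x8$ and send $\D$ into $D(\pm\frac12,\frac18)$. We regard
\[p_{s_1}\circ\cdots\circ p_{s_r}(x),\qquad x\in\D,\]
as a stack of symbols $s_1,\dots,s_r$ above the \emph{bottom value} $x$. A machine pushes a symbol by applying $p_\pm$. It pops one by reading and then applying $p_\pm^{-1}$. Larger alphabets and end markers are coded by blocks of fixed length.

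So any algorithm on finitely many stacks can be run by a machine, and it restores the bottom values exactly. In particular, two stacks can run a Turing machine, at the cost of a constant factor in time and space. To apply a letter to a bottom value, we move the stack to another register, apply the letter, and move the stack back.

The basic observation is the following. If two stacks share their top $600n$ symbols, then the corresponding points differ by $\O(\delta^6)$, also during a push or a pop. Moreover, they stay at distance at least $1/8$ from the boundary of the domains. By Cauchy's estimates, a bounded perturbation takes the same value at the two points up to $\O(\delta^6)$.

\subsection{Description of $M$}

The ten control registers are used as stacks:
\begin{itemize}
\item the \emph{record} holds the table of the simulated machine, the table of Proposition~\ref{words}(4), the current simulated state, and a bookmark, which includes the sign read so far, if any;
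\item the \emph{mailbox} holds the name of a letter, a sign, or a blank;
\item there are two \emph{counters} and two \emph{backups};
\item the \emph{clock} holds $n$ in unary;
\item there are three work stacks.
\end{itemize}
In each of them, the content lies on a \emph{cushion} of $600n$ fixed symbols. The first six are also \emph{sealed} by $600n$ fixed symbols on top of the content, except while they are being used. The work stacks are emptied down to their cushions after each use.

We need two kinds of routines. Neither moves the passive registers.
\begin{itemize}
\item \textsf{Next} reads the mailbox, advances the bookmark, and puts the name of the next letter in the mailbox. For a reading letter, only the register is named. If the letter is the last one of its word, \textsf{Next} also resets the record to the initial record of the next simulated state.
\item \textsf{Apply}$_t$ is defined for each letter $t$ of a control register, the pair $r_\pm$ counting as one. It applies $t$ to the bottom value of that register. If $t$ is a reading, it puts the sign in the mailbox.
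\end{itemize}

Such a routine $\mathsf S$ is never run directly. We choose a counter and a backup which $\mathsf S$ does not touch; this is why there are two of each. Let \textsf{Save} copy the record and the mailbox to the backup. Let \textsf{Restore} invert the letter applied by $\mathsf S$, if there is one, then restore the record and the mailbox from the backup, and empty the backup.

Take balanced lists $(\varphi_i)$ and $(\psi_i)$ for the set of passive registers, written in the original letters. To run a routine \emph{in the frame} $\varphi$ means to apply $\eps\varphi$ to the passive registers, run the routine, and apply $(\eps\varphi)^{-1}$. To \emph{rehearse} $\mathsf S$ means to do the following for $i=0,\dots,J$:
\begin{quote}
if $i<J$, run \textsf{Save} in the frame $\psi_{i+1}$;\\
run $\mathsf S$ in the frame $\varphi_i$;\\
if $i<J$, run \textsf{Restore} in the frame $\psi_{i+1}$.
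\end{quote}
The net effect is that of one run of $\mathsf S$. It is essential that each of the three routines is a single set of states, with one entrance and one exit, used for all $i$. While they run, $i$ is stored only in the sealed counter. Steps inside these routines are called \emph{hidden}, and all other steps are \emph{public}.

A \emph{tick} starts and ends at a state $o$, which is not visited in between. It goes as follows.
\begin{enumerate}
\item Rehearse \textsf{Next}.
\item Open the mailbox, replace the name $t$ found there by a blank, and seal it again. From here on, use states specific to $t$.
\item If $t$ belongs to a control register, rehearse \textsf{Apply}$_t$. If $t$ is a reading of a passive register, perform it and put the sign in the mailbox. Otherwise, apply $t$ as the very last step of the tick.
\end{enumerate}
Thus a tick applies one letter to the point formed by the passive registers and the bottom values of the control registers. We call this point the \emph{data}.

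By Proposition~\ref{words}(4), for large $n$ a tick has at most $\eps^{-1}$ steps, and all stacks have height at most $C_1n$. The constant $C_1$ is absolute, since everything that depends on $k$ occupies $\O(1)$ symbols.

We add two more pieces to $M$. The first is a cycle of $k$ states which halves each register in turn. The second is a routine \textsf{Birth}, with initial state $s_0$, described below. The graph of $M$ is then fixed, and we use the table of $M'$ in the record. Since this table is only data, there is no circularity.

\subsection{The substitution and the charts}\label{subs:charts}

For a state $s$, let $\iota_s(y)$ be the point in the copy $o$ whose data is $\delta y$, whose record is the initial record of $s$, whose clock holds $n$, whose mailbox is blank, and whose other stacks have no content. This is an injective affine contraction.

Let $e:s\to s'$ be an edge of $M'$ carrying the letter $t$. By Proposition~\ref{words}(1), for $y\in\overline{D_e}$ the orbit of $\iota_s(y)$ runs through the ticks of $W_t$, along a path $\sigma(e)$ independent of $y$. For all $z$ close to $z^0$,
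\begin{equation}\label{eq:exact}
M_{\sigma(e)}\circ\iota_s=\iota_{s'}\circ M'_e\quad\text{near }\overline{D_e}.
\end{equation}
Composing the $\iota_s$ with the cyclic permutation of the blocks identifies $M'$ with $M$. We can now check three of the four assertions of Proposition~\ref{key}.

Assertion (3) is given by the halving cycle.

For (2), let $\mathfrak d$ be the string made of the two tables and of $n$. Let $B$ be the set of points in the copy $s_0$ with $\mathfrak d$ stacked on the first register, nothing stacked on the others, and all bottom values in $\overline D(0,\frac12)$. The routine \textsf{Birth} halves every bottom value, pushes $\mathfrak d$ on the first register of block $1$, and multiplies all the data by $\delta$. It then sets up the control stacks with the initial record of $s_0$, and goes to $o$. It maps $B$ into the interior of $\iota_{s_0}(B)$.

For (4), note that ticks begin exactly at the visits to $o$. The path of a tick determines the record at its start, because \textsf{Save} reads the whole record. So one can tell from the path ahead whether a word $\sigma(e)$ starts at a given time, and which $e$ it is. If $\sigma(\xi)$ has period $p$, then its first $p$ edges form a concatenation of at most $p/2$ such words, and $\xi$ repeats after them.

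\subsection{The error of a tick}

Now perturb each edge $e$ of $M$ by its own bounded vector field $v_e$ on $D_e$.

\begin{lemma}\label{lem:tick}
For each letter $t$ there is a vector field $E_t$ on $D_t$, linear in $v$, which has only passive components and depends only on the passive coordinates, with the following property. For every passive register $b$, we have $\|E_t\|_b=\O(\eps^{-2}\|v\|_b)$, and the $b$-th component of the error of any tick applying $t$ is that of $E_t$ up to $\O(\delta^5\|v\|_b)$.
\end{lemma}

\begin{proof}
Assume $\|v\|_b=1$. Inside a tick, the derivative of the register $b$ is bounded below by a constant times $\eps$. Hence moving the control coordinates by $\O(\delta^6)$ at each step changes the $b$-th component of the error by $\O(\eps^{-2}\delta^6)$.

\medskip\noindent{\bf Public steps.} Two ticks applying the same letter $t$ have the same sequence of public steps. At corresponding steps, each control stack has the same top $600n$ symbols in both ticks. Indeed, whatever distinguishes them lies under a seal or under a cushion.

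Fix one such tick, or put $E_t=0$ if there is none. Let $E_t$ be the passive part of the total error of its public steps, with the control coordinates frozen, as a function of the passive coordinates at the start. It is defined on all of $D_t$, because the frames are admissible on the unit polydisk and a non-reading passive letter comes last. It is $\O(\eps^{-2})$. For any other tick applying $t$, the public steps contribute $E_t+\O(\eps^{-2}\delta^6)$.

\medskip\noindent{\bf Hidden steps.} Consider the $J+1$ runs of $\mathsf S$ in one rehearsal. At their start, the control registers differ only under the seals of the counter and of the backup, which $\mathsf S$ does not touch. So these runs follow the same path. Their control coordinates agree up to $\O(\delta^6)$ in these two registers, and exactly in the others.

Let $u=\O(\eps^{-1})$ be the passive part of the error of one run, as a function of the passive coordinates. Up to $\O(\eps^{-2}\delta^6)$, the runs together contribute $\sum(\eps\varphi_i)^*u$. By \eqref{eq:bal}, this is $\O(\eps^{q-1})=\O(\delta^5)$. The $J$ runs of \textsf{Save} and of \textsf{Restore} are treated in the same way, with the list $(\psi_i)$.
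\end{proof}

\begin{mproposition}\label{linear}
There is an absolute integer $C$ such that the following holds for large $n$. There are $X(v)$ and $\kappa(v)$, linear and continuous in $v$, such that for every edge $e:s\to s'$ of $M'$ carrying a letter $t$, the vector field
\[v'_e:=\iota_s^*\err(\sigma(e))-dX(t)-\dot\kappa(t)\]
on $D_e$ satisfies
\[\|v'\|_b\leq\delta^{1/3}\|v\|_b\ \text{ if $b$ is passive},\qquad\|v'\|_b\leq\delta^{-C}\|v\|_b\ \text{ otherwise}.\]
\end{mproposition}

\begin{proof}
Apply Proposition~\ref{words}(2) to the family $(E_t)$. This gives $X$ and $\kappa$. By their construction, their control components vanish, since those of $E_t$ do.

For passive $b$, the fields $E_t$ leave a remainder $\O(\delta^{1/2}\eps^{-2}\|v\|_b)$. By Proposition~\ref{words}(3), the remainders of Lemma~\ref{lem:tick} add up to $\O(\delta^{-4}\delta^5\|v\|_b)$. Both are less than $\frac12\delta^{1/3}\|v\|_b$ for large $n$.

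For a control register, $\sigma(e)$ has at most $\delta^{-2}\eps^{-1}$ steps. At each step, the derivative of the register with respect to $y_b$ is at least $\delta^2\,8^{-C_1n-1}$ in modulus. The second estimate follows.
\end{proof}

\section{The renormalization is attracting}\label{sec:attr}

It remains to prove Proposition~\ref{key}(1). Since $C$ does not depend on $k$ or $K$, we may take
\[K:=4C+2,\qquad k_0:=10K .\]
Fix $k\geq k_0$, and then a large $n$. On the Banach space of perturbations we use the norm
\[\|v\|:=\max_b\ \delta^{i(b)/4}\,\|v\|_b ,\]
where $i(b)$ is the number of the block containing $b$, and $i(b)=0$ for $b>10K$.

Renumber the registers so as to identify $M'$ with $M$. For $i<K-1$, the new block $i$ is the old block $i+1$. It was passive, so by Proposition~\ref{linear} it contributes at most $\delta^{1/3-1/4}\|v\|$ to $\|v'\|$. The registers $b>10K$ contribute at most $\delta^{1/3}\|v\|$. The new block $K-1$ is the old control block, and contributes at most $\delta^{(K-1)/4-C}\|v\|=\delta^{1/4}\|v\|$. Hence, for large $n$,
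\begin{equation}\label{eq:contr}
\|v'\|\leq\tfrac14\|v\| .
\end{equation}

Let $M^{z,v}$ be the system with maps $M_e+DM_e\cdot v_e$, the letters being taken with parameter $z$. Every system close to $M$ is of the form $M^{z^0,v}$ with $v$ small. For $(z,v)$ close to $(z^0,0)$, put
\[\iota^v_s:=\iota_s\circ\big(\id+X(v)\big),\]
and define the renormalized system by the maps
\[(\iota^v_{s'})^{-1}\circ M^{z,v}_{\sigma(e)}\circ\iota_s^v\quad\text{on }D_e .\]
The path $\sigma(e)$ is admissible on $\iota_s(\overline{D_e})$, and $X(v)$ is defined on $D(0,\rho)^k$. So all compositions take place in compact subsets of the domains, and these maps depend holomorphically on $(z,v)$.

Write the renormalized system as $M^{z',V(z,v)}$, where $z'$ is $z+\kappa(v)$ with the registers renumbered. By \eqref{eq:exact}, $V(z,0)=0$ for all $z$ close to $z^0$. By construction, the partial derivative $\partial_vV(z^0,0)$ is the operator $v\mapsto v'$. So by \eqref{eq:contr} and continuity, in a neighborhood of $(z^0,0)$ we have
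\[\|V(z,v)\|\leq\tfrac12\|v\|\qquad\text{and}\qquad|z'-z^0|\leq|z-z^0|+\|\kappa\|\,\|v\| .\]

Starting from $(z^0,v_0)$ with $v_0$ small enough, we can therefore iterate forever. We get a sequence $(z_m,v_m)$ with
\[\|v_m\|\leq2^{-m}\|v_0\|\qquad\text{and}\qquad|z_m-z^0|\leq2\|\kappa\|\,\|v_0\| .\]
The systems $F^m:=M^{z_m,v_m}$ and the charts $\iota_s^m:=\iota_s^{v_m}$, restricted to $D(0,2Q)^k$, satisfy assertion (1). Together with \S\ref{subs:charts}, this proves Proposition~\ref{key}, and with it the Main Theorem.\qed

\end{document}
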